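\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\cP}{\mathcal P}
\newcommand{\frh}{\mathfrak h}
\newcommand{\sfH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\der}{\mathrm d}
\newcommand{\sh}{\mathbin{\#}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Localisation is dense for limit-periodic Schr\"odinger operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A periodic Schr\"odinger operator has purely absolutely continuous spectrum. We prove that on $\Z$ and $\Z^2$ an arbitrarily small limit-periodic perturbation turns any such operator into one with a basis of uniformly exponentially localised eigenfunctions, simultaneously for all elements of the hull. On $\R$ and $\R^2$ the same holds below any prescribed energy, and pure point spectrum at all energies is dense as well. The perturbation first divides the space into very weakly coupled rooms and then removes the resonances between them, one scale after another.
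\end{abstract}

\maketitle

\section{Introduction}

A potential on $\X=\Z^d$ or $\X=\R^d$ is called \emph{limit-periodic} if it is a uniform limit of periodic ones. To be specific, fix a set $\cP=\{p_1<p_2<\dots\}$ of positive integers, each dividing the next. We call $V$ \emph{periodic} if it is real, continuous and invariant under $p\Z^d$ for some $p\in\cP$, and we denote by $\LP(\X)$ the uniform closure of these functions. The choice $p_m=m!$ gives all limit-periodic potentials on $\Z^d$. The \emph{hull} of $V$ is the uniform closure of its translates. We study the operator
\[
  H_V=-\Delta+V \qquad\text{in } L^2(\X),
\]
where on the lattice $\Delta$ is the sum over nearest neighbours. If $V$ is periodic, the spectrum of $H_V$ is purely absolutely continuous.

In one dimension, absolutely continuous spectrum is dense in $\LP$, while singular continuous spectrum is generic \cite{AS,Avila,DG0}. Point spectrum is harder to obtain. Examples on the line were announced by Molchanov and Chulaevskii \cite{MC}. P\"oschel \cite{Poschel} constructed potentials on $\Z^d$ with exponentially localised eigenfunctions, and Damanik and Gan \cite{DG1,DG2} obtained such localisation uniformly over the hull. These lattice examples require large coupling. Damanik and Gan asked whether pure point spectrum is a dense phenomenon, see \cite{DG1} and \cite[Problem~1]{Gan}. On $\Z$, its density was proved by Damanik and Gorodetski \cite{DGor} with the Kunz--Souillard method. That method is one-dimensional, and their theorem gives neither exponential decay nor a statement about every element of the hull; see also the questions in \cite[Sec.~10]{DF}.

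In the plane, Karpeshina and Lee \cite{KL} proved that rapidly approximated potentials have absolutely continuous spectrum at high energies. Singular spectra at small coupling have been obtained by separation of variables \cite{DFG}, but separable potentials form a nowhere dense set. To our knowledge, it has remained open whether point spectrum is dense in any dimension $d\ge2$, and whether uniform localisation is dense even for $d=1$. We answer both questions affirmatively in dimensions up to two.

Say that $H_V$ is \emph{uniformly localised below $R$}, with constants $C,\gamma>0$, if its spectral subspace for $(-\infty,R]$ has an orthonormal basis of eigenfunctions $\psi_n$ such that, for suitable centres $x_n\in\X$,
\begin{equation}\label{ULE}
  \|\psi_n\|_{L^2(x+[0,1)^d)}\le C e^{-\gamma|x-x_n|}\qquad\text{for all $n$ and all $x\in\X$.}
\end{equation}
Points of $\R^d$ are measured in the maximum norm. Our main result is the following.

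\begin{Theorem}\label{thm:main}
Let $d\in\{1,2\}$.
\begin{enumerate}
\item[(i)] For every $R\in\R$ there is a dense set of $V\in\LP(\X)$ such that $H_U$ is uniformly localised below $R$ for all $U$ in the hull of $V$, with constants independent of $U$. If $\X=\Z^d$, this holds with $R=\infty$.
\item[(ii)] There is a dense set of $V\in\LP(\R^d)$ such that the whole spectrum of $H_V$ is pure point.
\end{enumerate}
\end{Theorem}

The strategy comes from the construction of a quasi-conical domain with an embedded eigenvalue by Krej\v{c}i\v{r}\'ik and Lotoreichik \cite{KrLo}. They add cubes one at a time. Each new cube is tuned so as not to resonate with the eigenvalue already present, and it is coupled so weakly that the eigenfunctions form a Cauchy sequence. Our proof of part~(ii) follows this pattern closely. In part~(i) we carry out the detuning for all energies and all positions at once.

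The difficulty is that a small potential provides no Dirichlet walls. We build a substitute as follows. After enlarging the period and perturbing slightly, the Bloch bands are short and do not touch. A slowly varying potential then confines each band to a neighbourhood of its level curves. In the plane one level always percolates. We cut this level at places where the potential is affine with an irrational slope, so that the motion there consists of bounded Bloch oscillations. As a result, every solution can be truncated to a room of size $L$ with an error $O(L^{-\infty})$. This error plays the role of the size of the windows in \cite{KrLo}.

Several further ingredients are borrowed. The reduction to a single band is the adiabatic theory of Bloch electrons \cite{Nenciu,PST}, and localisation by a constant field is the Wannier--Stark effect, see \cite{GKK}. The induction over scales is a deterministic form of the multiscale analysis of von Dreifus and Klein \cite{vDK}. Hierarchical random parameters were used by Chulaevsky \cite{Chulaevsky} to obtain uniform localisation at large coupling. That an averaged local perturbation removes spectral weight from a small set is classical \cite{SW,CH}.

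Two recent results concern other classes of potentials. Avila and Damanik \cite{AD} show that pure point spectrum is generic in $\ell^\infty(\Z)$, and the preprint \cite{OAI} obtains it for the two-dimensional Anderson model with uniform distribution at every disorder. Neither applies to limit-periodic potentials.

The paper is organised in the following way. Section~\ref{sec:pre} collects facts about periodic operators, a symbolic calculus and three standard tools. In Section~\ref{sec:simple} we separate the bands, and in Section~\ref{sec:rooms} we construct the rooms. Parts~(i) and~(ii) of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}. Section~\ref{sec:discussion} describes what is left open.

\section{Preliminaries}\label{sec:pre}

\subsection{Periodic operators}\label{ssec:floquet}
Let $V$ be $p\Z^d$-periodic, $\frh:=L^2(\X/p\Z^d)$ and $\Gamma^*:=(2\pi/p)\Z^d$. The Floquet transform decomposes $H_V$ into the fibres $h(k)=e^{-ik\cdot x}H_Ve^{ik\cdot x}$ acting in $\frh$. Their eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\dots$ are $\Gamma^*$-periodic. The ranges of these functions are the \emph{bands}, and their union is $\sigma(H_V)$. For $E\in\sigma(H_V)$ the equation $H_Vu=Eu$ has a non-trivial solution with $p\Z^d$-periodic modulus. We call $k$ \emph{symmetric} if $2k\in\Gamma^*$.

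By the min-max principle, $\lambda_j$ on the lattice and $(\lambda_j+\|V\|_\infty)^{1/2}$ in the continuum are Lipschitz in $k$ with constants depending only on $d$. Hence
\begin{equation}\label{short}
  \text{every band meeting $(-\infty,R]$ has length at most $C/p$,}
\end{equation}
where $C$ depends only on $d$, $R$ and a bound for $\|V\|_\infty$. The next fact is a consequence of the reality of $V$. On the lattice all smoothness assumptions in $x$ are void.

\begin{prop}[\cite{Nenciu,Panati}]\label{prop:section}
Let $V$ be smooth, $d\le2$, and let $\lambda_j(k)$ be simple for all $k$. Then there is a normalised eigenvector $e(k)$, smooth in $k\in\R^d$, with $e(k+\gamma)=e^{-i\gamma\cdot x}e(k)$ for $\gamma\in\Gamma^*$.
\end{prop}

\subsection{Symbols}\label{ssec:symbols}
Let $V$ be smooth. Denote by $\frh^s$ and $H^s$ the Sobolev spaces on $\X/p\Z^d$ and on $\X$; on the lattice they do not depend on $s$. A \emph{symbol} is a function $A(X,k)$ on $\R^d\times\R^d$ with values in the operators on $\frh^\infty=\bigcap_s\frh^s$ which has two properties. First, $A(X,k+\gamma)=e^{-i\gamma\cdot x}A(X,k)e^{i\gamma\cdot x}$ for $\gamma\in\Gamma^*$. Second, for all $r,s$ there is $s'$ such that $A$ is a $C^r$ map into the bounded operators $\frh^{s'}\to\frh^s$. We also use \emph{scalar} symbols, \emph{columns} (smooth $\frh^\infty$-valued functions transforming as in Proposition~\ref{prop:section}) and \emph{rows} (adjoints of columns).

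\emph{Formal} symbols are formal power series in $\hbar$ with such coefficients. They are multiplied by the associative rule
\[
  A\sh B=\sum_\nu\frac{(-i\hbar)^{\nu_1+\dots+\nu_d}}{\nu!}\,\partial_k^\nu A\,\partial_X^\nu B ,
\]
and $[A,B]:=A\sh B-B\sh A$. This product is local in $(X,k)$. A formal symbol is invertible wherever its leading coefficient is invertible as a symbol.

For fixed $X$, let $A(X)$ be the periodic operator with fibres $A(X,k)$. If $A$ has compact support in $X$ and $0<\hbar\le1$, put
\begin{equation}\label{Op}
  ({\rm Op}(A)\psi)(x):=(A(X)\psi)(x)\big|_{X=\hbar x}
  =(2\pi)^{-d}\int e^{i\hbar\xi\cdot x}\,(\hat A(\xi)\psi)(x)\,\der\xi ,
\end{equation}
where the hat denotes the Fourier transform in $X$. We also set ${\rm Op}(h):=H_V$. Conjugation by $e^{i\hbar\xi\cdot x}$ shifts the argument $k$ of a periodic operator by $\hbar\xi$. Taylor's formula in this shift and the rapid decay of the Fourier transforms show that for every $M$ there is $s$ with
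\begin{equation}\label{product}
  \big\|{\rm Op}(A){\rm Op}(B)-{\rm Op}\big((A\sh B)_{<M}\big)\big\|_{H^s\to L^2}\le C\hbar^M .
\end{equation}
The subscript means truncation of the series before $\hbar^M$. The constant depends on the supports and on finitely many derivatives of $A$ and $B$. Either factor may be $h$.

\begin{lem}\label{lem:calculus}
Let $\xi$ be a formal scalar symbol with real leading coefficient $\xi_0$. To each $f\in C^\infty(\R)$ one can assign a formal scalar symbol $f[\xi]$ with the following properties. If $f$ equals a constant near $\xi_0(z)$, then $f[\xi]$ equals this constant near $z=(X,k)$. If $[a,\xi]=0$ on an open set, then $[a,f[\xi]]=0$ there.
\end{lem}

\begin{proof}
Set $f[\xi](z):=\sum_m f^{(m)}(s)\,(\xi-s)^{\# m}(z)/m!$ with $s=\xi_0(z)$. The coefficient of $\hbar^r$ in $(\xi-s)^{\# m}$ is a sum of products of $m$ factors, at least $m-2r$ of which equal $\xi_0-s$. So the coefficient of $\hbar^r$ in $f[\xi]$ has the form $\sum_{m\le2r}f^{(m)}(\xi_0)P_{r,m}$, with smooth $P_{r,m}$ independent of $f$. The first property follows from the definition. For a polynomial $f$, the symbol $f[\xi]$ is the corresponding $\#$-polynomial in $\xi$, and the second property holds. A given coefficient of $[a,f[\xi]]$ at $z$ involves only finitely many derivatives of $f$ at $\xi_0(z)$, so the general case reduces to that of polynomials.
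\end{proof}

\subsection{Three standard tools}\label{ssec:tools}
In the first two statements $V$ is any bounded real potential.

\begin{prop}[{\cite[Sec.~C.5]{Simon}, \cite[Sec.~7]{Kirsch}}]\label{prop:shnol}
The spectral measures of $H_V$ are carried by the set of $E$ for which $H_Vu=Eu$ has a non-trivial polynomially bounded solution.
\end{prop}

\begin{prop}[{\cite[Sec.~4]{CH}}]\label{prop:average}
There is an absolute constant $C$ such that, for every bounded function $\chi\ge0$, every $\phi\in L^2(\X)$ and every finite union of intervals $B$,
\[
  \int_0^1\big\|1_B(H_V+s\chi^2)\,\chi\phi\big\|^2\,\der s\le C\,|B|\,\|\phi\|^2 .
\]
\end{prop}

\begin{prop}[{Lov\'asz local lemma, \cite[Cor.~5.1.2]{AlonSpencer}}]\label{prop:LLL}
Consider finitely many events of probability at most $\rho$, each independent of the family of all but at most $D$ of the others. If $e\rho(D+1)\le1$, then with positive probability none of them occurs.
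\end{prop}

\section{Simple bands}\label{sec:simple}

By the rule of von Neumann and Wigner, a double eigenvalue of a Hermitian matrix costs three real conditions. One therefore expects that bands in two dimensions generically do not touch; compare \cite{CdV} for small potentials. We prove the version that we need.

\begin{prop}\label{prop:simple}
Let $d\le2$, $p\ge3$ and $J\in\N$, with $J\le p^d$ on the lattice. Every continuous real $p\Z^d$-periodic potential is a uniform limit of smooth ones, of the same period, for which $\lambda_1(k),\dots,\lambda_J(k)$ are simple eigenvalues for all $k$.
\end{prop}

The proof takes the rest of this section.

\subsubsection*{Symmetric quasimomenta}
We may assume that $V$ is smooth. If $u_1,u_2$ are orthonormal eigenvectors of $h(k)$ with the same eigenvalue, then $\bar u_1u_2$ and $|u_1|^2-|u_2|^2$ cannot both vanish identically. Some real potential therefore has a non-scalar compression to the eigenspace and splits the eigenvalue. After finitely many small perturbations, $\lambda_1,\dots,\lambda_J$ are simple at all symmetric $k$, and this is an open condition.

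For $d=1$ this finishes the proof. Indeed, at a double eigenvalue all solutions have the Floquet multiplier $e^{ipk}$, and complex conjugation shows that it is real. From now on $d=2$.

\subsubsection*{The lattice}
Put $N=p^2$ and write $h(k)-\lambda=D-A(k)$, where $D=V-\lambda\in\R^N$ is diagonal. Let $Z_k$ be the set of $D$ with $\dim\ker(D-A(k))\ge2$. We claim that
\begin{equation}\label{dims}
\begin{aligned}
  &\dim Z_k\le N-3 &&\text{for all $k$},\\
  &\dim Z_k\le N-4 &&\text{off the zero set of a non-trivial trigonometric polynomial.}
\end{aligned}
\end{equation}
These sets are semialgebraic in $D$, $e^{ik_1}$ and $e^{ik_2}$; see \cite{BCR} for the dimension theory. Given \eqref{dims}, the pairs $(k,D)$ with $D\in Z_k$ form a set of dimension at most $N-2$. The potentials $V=D+\lambda$ with a multiple eigenvalue then form a set of dimension at most $N-1$, as required.

For large $D$ the Neumann series writes the entry $G_{xy}$ of $G=(D-A(k))^{-1}$ as a sum over walks from $x$ to $y$ on the discrete torus. A walk with displacement $n\in\Z^2$ contributes $e^{ik\cdot n}$ times the product of $1/D_v$ over the visited sites $v$.

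Suppose that $\dim Z_k\ge N-m$, where $m\in\{2,3\}$. Then there are distinct sites $x_1,\dots,x_m$ such that the projection of $Z_k$ to the remaining coordinates $D'$ has an interior point. On a smaller open set of $D'$ the corresponding block of $D-A(k)$ is invertible. There the $m\times m$ Schur complement $S$ has rank at most $m-2$ for some choice of $D_{x_1},\dots,D_{x_m}$. The off-diagonal entries of $S$ are rational functions of $D'$ alone, and $S^{-1}=(G_{x_ix_j})$ whenever both sides are defined.

If $m=2$, it follows that $S_{12}$ and hence $G_{x_1x_2}$ vanish identically in $D$. This is false, since a shortest path is the only walk from $x_1$ to $x_2$ contributing its monomial. The first line of \eqref{dims} follows.

If $m=3$, then $S_{12}S_{23}S_{31}$ is real on an open set, hence identically. So a diagonal unitary conjugates $S$ to a real matrix, and
\[
  G_{x_1x_2}G_{x_2x_3}G_{x_3x_1}=\sum_{n\in\Z^2}c_n\,e^{ipk\cdot n}
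\]
is real for all $D$. Here $c_n$ is a power series in the variables $1/D_v$ with non-negative coefficients. It counts the closed walks $x_1\to x_2\to x_3\to x_1$ with displacement $pn$. There are finitely many triples, so it suffices to find for each of them some $n$ with $c_n\ne c_{-n}$. In doing so we may relabel the sites and apply symmetries of the lattice.

Assume that the first coordinates of the three sites are distinct, and label the sites in their cyclic order. Then $n=(1,0)$ can be achieved with $p$ horizontal steps, while $n=(-1,0)$ needs more. The least number of vertical steps is the same in both cases, so $c_n\ne c_{-n}$. Distinct second coordinates are treated alike.

Otherwise we may take $x_1=(0,0)$, $x_2=(a,0)$ and $x_3=(a,b)$, with $0<a\le p/2$ and $0<b<p$. The walk along straight segments through $(0,0)$, $(a,0)$, $(a,b)$, $(p,b)$, $(p,p)$ has length $2p$ and avoids the site $(p-1,0)$. A walk of length $2p$ with $n=(-1,-1)$ makes only negative steps, and its last two legs use up all vertical ones. So it begins with a step to $(p-1,0)$. Thus $c_{(1,1)}\ne c_{(-1,-1)}$, and \eqref{dims} is proved.

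\subsubsection*{The continuum}
Identify $\R^2$ with $\mathbb C$. We first arrange that on no disc does $V$ have the form
\begin{equation}\label{Liouville}
  V=\lambda+|F'|^2\big(f_1(\operatorname{Re}F)+f_2(\operatorname{Im}F)\big),
\end{equation}
with $F$ holomorphic and $f_1,f_2$ smooth. Normalise $F(x_0)=0$. The $7$-jet at $x_0$ of the right-hand side is a polynomial in $\lambda$, the numbers $F'(x_0),\dots,F^{(8)}(x_0)$ and their conjugates, and the $7$-jets of $f_1,f_2$ at $0$. These are $33$ real parameters, so the resulting jets form a null set in the $36$-dimensional space of $7$-jets. Take a finite-dimensional space of trigonometric polynomials realising all $7$-jets at every point. Adding almost any of its elements to $V$ avoids the null set at all rational points, and so excludes \eqref{Liouville}.

Now let $k$ be non-symmetric and let $\Pi$ be a two-dimensional subspace of $\ker(h(k)-\lambda)$. We claim that the compressions of smooth real potentials to $\Pi$ fill the four-dimensional space of Hermitian operators on $\Pi$.

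If not, a non-zero Hermitian form vanishes on $(\psi_1(x),\psi_2(x))$ for all $x$, where $\psi_1,\psi_2$ is a basis of $e^{ik\cdot x}\Pi$. The form is indefinite, because $\psi_1,\psi_2$ are independent. After a change of basis, $\operatorname{Im}\bar\psi_1\psi_2=0$. On some disc we can thus write $\psi_1=\rho e^{i\phi}$ and $\psi_2=r\psi_1$, with $\rho>0$ and $\phi,r$ real. By unique continuation, $r$ is constant on no open set. Neither is $\phi$, for otherwise $\psi_1$ would be a multiple of a real function and $k$ would be symmetric. So we may assume that $\nabla\phi$ and $\nabla r$ do not vanish on the disc. The equations for $\psi_1,\psi_2$ give
\[
  \operatorname{div}(\rho^2\nabla\phi)=\operatorname{div}(\rho^2\nabla r)=\nabla\phi\cdot\nabla r=0,
  \qquad V-\lambda=\frac{\Delta\rho}{\rho}-\nabla\phi\cdot\nabla\phi .
\]
In the local coordinates $(\phi,r)$ the Euclidean metric is $A^2\der\phi^2+B^2\der r^2$. The divergence equations say that $\rho^2B/A=f(r)^2$ and $\rho^2A/B=g(\phi)^2$ with positive $f,g$. Hence $\rho^2=fg$, and the metric is conformal to $\der s^2+\der t^2$, where $\der s=g\,\der\phi$ and $\der t=\pm f\,\der r$. For one choice of sign $F=s+it$ is holomorphic, and
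\[
  V-\lambda=|F'|^2\Big(\frac{\partial_s^2\sqrt g}{\sqrt g}-\frac1{g^2}+\frac{\partial_t^2\sqrt f}{\sqrt f}\Big).
\]
This is of the form \eqref{Liouville}, a contradiction. The claim is proved.

The planes $\Pi$ belonging to $\lambda_1(k),\dots,\lambda_J(k)$, with $k$ in a closed cell of $\Gamma^*$, form a compact set, and no symmetric $k$ occurs. So one finite-dimensional space $\mathcal V$ of smooth potentials gives the surjectivity for all of them. By compactness it does so also for the planes belonging to $V+v$, with $v\in\mathcal V$ small.

Consider a point $(v,k,\lambda)$ at which one of these eigenvalues has multiplicity $m\ge2$. Nearby points of the same multiplicity are zeros of the $m\times m$ Schur complement onto the eigenspace. Its derivative in $v$ at the given point is the compression, so any of its principal $2\times2$ blocks is a submersion. The points with a multiple eigenvalue are therefore covered by countably many submanifolds of codimension four in $\mathcal V\times\R^3$. Their projection to $\mathcal V$ is a null set. This proves Proposition~\ref{prop:simple}. \qed

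\section{Rooms with small windows}\label{sec:rooms}

Let $d\le2$. Fix a periodic potential $V_0$, a number $\eps\in(0,\frac13)$ and $R\ge\|V_0\|_\infty+2d+2$, and put $\beta:=\eps/10$. By \eqref{short} and Proposition~\ref{prop:simple} there are $p\in\cP$ and a smooth $p\Z^d$-periodic $V$ with $\|V-V_0\|_\infty\le\eps$ and the following property. The bands of $H_V$ which meet $(-\infty,R+2]$, say those of $\lambda_1,\dots,\lambda_J$, have length at most $\beta$, and these eigenvalues are simple for all $k$.

Put $\delta:=\frac1{20}$ and choose smooth functions on $\R$ as follows.
\begin{itemize}
\item $g_1,g_2$ are $1$-periodic, take values in $[-1,1]$ and vanish exactly on $\frac12\Z$. Within distance $\delta$ of $\pm\frac14+\Z$ they equal $\pm1$. Within distance $\delta$ of $\frac12\Z$ they are affine, with slopes $\pm1$ for $g_1$ and $\pm\sqrt2$ for $g_2$.
\item $\Phi$ is odd and non-decreasing, $|\Phi|\le2$, and $\Phi(s)=s$ on $[-1,1]$.
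\item $\theta\ge0$ is supported in $(-1,1)$, satisfies $\sum_{n\in\Z}\theta(\cdot-n)=1$, and is locally constant within distance $\delta$ of $\frac12\Z$.
\end{itemize}
Let $g(X):=\sum_{i\le d}g_i(X_i)$. For $\Lambda\ge1$, $t\in[0,\beta]^{\Z^d}$ and $L\in\cP$ with $L\ge p$, define
\begin{equation}\label{Ht}
  w_t(X):=\eps\,\Phi\big(\Lambda g(X)\big)+\sum_{\alpha\in\Z^d}t_\alpha\prod_{i\le d}\theta(X_i-\alpha_i),
  \qquad H[t]:=H_V+w_t(x/L).
\end{equation}
Then $|w_t|\le3\eps$ and $\sigma(H[t])\subset[-R,\infty)$. On the lattice $\sigma(H[t])\subset[-R,R]$. A translation by $L\alpha$ amounts to a shift of $t$, and adding a constant to all $t_\alpha$ adds this constant to $H[t]$.

\begin{prop}\label{prop:rooms}
One can fix $\Lambda$ so that the following holds for every $M$ and all sufficiently large $L$. Let $t\in[0,\beta]^{\Z^d}$ and $|E|\le R$, and let $u$ be any solution of $H[t]u=Eu$ on $\X$. Then there is $\psi\in H^2$, supported in $\{|x|<3L\}$ and equal to $u$ on $\{|x|\le L\}$, with
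\[
  \|(H[t]-E)\psi\|\le C_M L^{-M}\|u\|_{L^2(\{|x|<4L\})}.
\]
The constant $C_M$ does not depend on $L$, $t$, $E$ or $u$.
\end{prop}

The proof has three steps. Write $w=w_t$ and $\sfH(X,k):=h(k)+w(X)$.

\subsubsection*{Step 1: reduction to single bands}
For each $j\le J$ we construct a formal column $e_j$, a formal row $e_j'$ and a formal scalar $a_j=\lambda_j+w+O(\hbar)$ such that
\begin{equation}\label{intertwine}
  \sfH\sh e_j=e_j\sh a_j,\qquad e_j'\sh\sfH=a_j\sh e_j',\qquad e_i'\sh e_j=\delta_{ij}.
\end{equation}
Drop the index $j$ and denote the coefficient of $\hbar^r$ by a superscript. Take $e^{(0)}$ from Proposition~\ref{prop:section} and put $a^{(0)}=\lambda+w$. At order $r\ge1$ the first equation reads
\begin{equation}\label{recursion}
  (h-\lambda)e^{(r)}-a^{(r)}e^{(0)}=f^{(r)} .
\end{equation}
Here $f^{(r)}$ is a linear combination of the terms $\partial_k^\nu e^{(m)}\partial_X^\nu a^{(l)}$ and $\partial_k^\nu h\,\partial_X^\nu e^{(m)}$ with $m,l<r$, and $a^{(0)}$ occurs only with $\nu\ne0$. Since $\lambda$ is simple, \eqref{recursion} has a unique solution with $e^{(r)}\perp e^{(0)}$.

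The function $w$ enters \eqref{recursion} only through its derivatives. By induction, on any open set where $w$ has a constant gradient $F$,
\begin{equation}\label{affine}
  a=w(X)+\mu_F(k),
\end{equation}
with a formal scalar symbol $\mu_F=\lambda+O(\hbar)$ which depends neither on $X$ nor on $t$.

The same recursion gives a row $\tilde e$ with leading coefficient $(e^{(0)})^*$ and a scalar $\tilde a$ such that $\tilde e\sh\sfH=\tilde a\sh\tilde e$. The scalar $s=\tilde e\sh e=1+O(\hbar)$ satisfies $\tilde a\sh s=s\sh a$. Hence $e':=s^{-1}\sh\tilde e$ satisfies the second equation in \eqref{intertwine}, and $e'\sh e=1$. For $i\ne j$ the scalar $s_{ij}=e_i'\sh e_j$ obeys $a_i\sh s_{ij}=s_{ij}\sh a_j$. Its first non-zero coefficient would be annihilated by the nowhere vanishing function $\lambda_i-\lambda_j$. So $s_{ij}=0$.

\subsubsection*{Step 2: a cut-off for each band}
Fix $j\le J$, write $a=a_j$ and let
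\[
  \mathcal O:=\{(X,k)\colon|\lambda_j(k)+w(X)-E|<\beta\}.
\]
We construct a formal scalar symbol $y$ such that
\begin{equation}\label{y}
  y=1\ \text{ for $X$ near }[-1,1]^d,\qquad y=0\ \text{ for }|X|\ge\tfrac52,\qquad [a,y]=0\ \text{ on }\mathcal O .
\end{equation}
With $\kappa:=E-\min\lambda_j$ we have
\begin{equation}\label{shell}
  0\le(\lambda_j+w-E)-\big(\eps\Phi(\Lambda g)-\kappa\big)\le2\beta .
\end{equation}
In each case below, $\varphi\in C_0^\infty((-\frac52,\frac52))$ equals $1$ on $[-\frac32,\frac32]$, and we only specify the support of $\varphi'$.

Suppose that $\kappa\ge3\beta$. If some $X_i$ is within $\delta$ of $-\frac14+\Z$, then $g(X)\le0$, and $(X,k)\notin\mathcal O$ by \eqref{shell}. Take $\supp\varphi'$ within $\delta$ of $\{-\frac94,\frac74\}$ and put $y=\prod_i\varphi(X_i)$. This function is locally constant on $\mathcal O$, so \eqref{y} holds. If $\kappa\le-\beta$, argue in the same way near $\{-\frac74,\frac94\}$, where $g\ge0$.

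There remains the percolating case $-\beta\le\kappa\le3\beta$. Here \eqref{shell} gives
\begin{equation}\label{level}
  |\Lambda g(X)|<\tfrac12\qquad\text{on }\mathcal O .
\end{equation}
If $d=1$, either of the previous choices works, since $|g|=1$ on $\supp\varphi'$. Let $d=2$ and put
\[
  m:=\min\big\{|g_i(s)|\colon i=1,2,\ \dist(s,\tfrac12\Z)\ge\tfrac\delta2\big\}\in(0,\tfrac\delta2].
\]
For $P\in(\frac12\Z)^2$, the function $w$ has the constant gradient $F_P=\eps\Lambda(\pm1,\pm\sqrt2)$ on the open set
\[
  N_P:=\{X\colon|X-P|<\tfrac\delta2,\ |\Lambda g(X)|<1\}.
\]
Solve, at each order in $\hbar$, the equations
\begin{equation}\label{cohom}
  F_P\cdot\nabla_k c_{P,i}=\partial_{k_i}\mu_{F_P},\qquad i=1,2,
\end{equation}
for smooth periodic $c_{P,i}(k)$ of mean zero. This is possible by Fourier series, because the right-hand side has mean zero and $|n_1\pm\sqrt2n_2|\ge(3|n|)^{-1}$ for $n\in\Z^2\setminus\{0\}$. The leading coefficient of $c_{P,i}$ is real and bounded by $C/(\eps\Lambda)$, where $C$ depends only on $\lambda_j$. We now fix $\Lambda\ge2/m$ so large that this bound is less than $m/8$ for all $j\le J$.

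Choose $\chi\in C_0^\infty((-\delta,\delta)^2)$ with $0\le\chi\le1$ and $\chi=1$ for $|X|\le\delta/2$. Take $\supp\varphi'$ within $m/8$ of $\{-2,2\}$, and use Lemma~\ref{lem:calculus} to define
\[
  \xi_i:=X_i+\sum_P\chi(X-P)\,c_{P,i}(k),\qquad y:=\varphi[\xi_1]\sh\varphi[\xi_2].
\]
The first two conditions in \eqref{y} follow from that lemma. For the third, let $(X,k)\in\mathcal O$.

If $|X-P|<\delta/2$ for some $P$, then $X\in N_P$ by \eqref{level}. Over $N_P$, equations \eqref{affine} and \eqref{cohom} give
\[
  [a,\xi_i]=-i\hbar\big(\partial_{k_i}\mu_{F_P}-F_P\cdot\nabla_kc_{P,i}\big)=0 ,
\]
and so $[a,y]=0$ there.

Otherwise one coordinate of $X$ is at distance at least $\delta/2$ from $\frac12\Z$. If the other were within $m/4$ of $\frac12\Z$, we would have $|g(X)|\ge m-\sqrt2m/4>m/2$, contrary to \eqref{level}. So both coordinates are at distance more than $m/4$ from $\frac12\Z$. The leading coefficients of $\xi_1,\xi_2$ then lie outside $\supp\varphi'$, and $y$ is constant near $(X,k)$. This proves \eqref{y}.

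In all cases, define $y':=y$ on $\mathcal O$, and $y':=(a-E)\sh y\sh(a-E)^{-1}$ where $|\lambda_j+w-E|>\beta/2$. By \eqref{y} the two definitions agree on the overlap. Restoring the index, we obtain a formal symbol $y_j'$ which vanishes for $|X|\ge\frac52$ and satisfies
\begin{equation}\label{yy}
  (a_j-E)\sh y_j=y_j'\sh(a_j-E).
\end{equation}

\subsubsection*{Step 3: truncation of a solution}
By \eqref{intertwine}, the formal symbol $\pi:=\sum_{j\le J}e_j\sh e_j'$ is idempotent and commutes with $\sfH$. We have $\lambda_j+w-E\ge1$ for $j>J$. So for a large constant $C$ the leading coefficient of $K:=\sfH-E+C\pi$ is at least $1$, and $K$ is invertible. Moreover, $(1-\pi)\sh(\sfH-E)=K\sh(1-\pi)$. Take $y_0\in C_0^\infty((-\frac52,\frac52)^d)$ equal to $1$ near $[-1,1]^d$, and set
\begin{align*}
  q&:=\sum_{j=1}^J e_j\sh y_j\sh e_j'+(1-\pi)\sh y_0\sh(1-\pi),\\
  q'&:=\sum_{j=1}^J e_j\sh y_j'\sh e_j'+(\sfH-E)\sh(1-\pi)\sh y_0\sh K^{-1}\sh(1-\pi).
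\end{align*}
Both symbols vanish for $|X|\ge\frac52$, and $q=1$ for $|X|\le1$. By \eqref{intertwine} and \eqref{yy},
\begin{equation}\label{qq}
  (\sfH-E)\sh q=q'\sh(\sfH-E).
\end{equation}
Every derivative of $w$ is bounded uniformly in $t$, and the leading coefficients that we inverted are bounded away from zero uniformly in $t$ and $E$. So every derivative of every coefficient of $q$ and $q'$ is bounded uniformly in these parameters.

Now let $\hbar=1/L$. Choose $\rho\in C_0^\infty((-4,4)^d)$ equal to $1$ for $|X|\le\frac72$, and put
\[
  v:=\rho(\hbar x)u,\qquad\psi:={\rm Op}(q_{<M})v .
\]
By \eqref{Op}, the function $\psi$ has the required support and equals $u$ for $|x|\le L$. Interior elliptic estimates on unit balls give $\|v\|_{H^s}\le C_s\|u\|_{L^2(\{|x|<4L\})}$ for every $s$.

Cutting $w$ off smoothly outside $[-4,4]^d$ changes neither \eqref{qq} nor the action of $H[t]$ on $v$ and $\psi$. So \eqref{product} applies and yields, for some $s$,
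\[
  (H[t]-E)\psi={\rm Op}(q'_{<M})(H[t]-E)v+O\big(\hbar^M\|v\|_{H^s}\big)\qquad\text{in }L^2 .
\]
For large $L$ we have $(H[t]-E)v=\zeta(\hbar x)(H[t]-E)v$, with a fixed $\zeta\in C_0^\infty(\R^d)$ vanishing on $[-3,3]^d$. Since $q'_{<M}\sh\zeta=0$, the first term on the right is also $O(\hbar^M\|v\|_{H^s})$ by \eqref{product}, after increasing $s$. This proves Proposition~\ref{prop:rooms}. \qed

\section{Uniform localisation}\label{sec:proof1}

In this section we prove Theorem~\ref{thm:main}\,(i). We keep the notation of Section~\ref{sec:rooms}; enlarging $R$ only strengthens the claim. The potential of $H[t]$ is within $4\eps$ of the arbitrary periodic potential $V_0$. So it suffices to find $L$ and $t$ for which it belongs to $\LP(\X)$ and has the asserted property. Constants $C$ below do not depend on $L$ or $n$, and $L$ is taken sufficiently large.

Define the rooms and the cubes of rooms
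\[
  Q_\alpha:=L\alpha+[0,L)^d,\qquad B(\alpha,r):=\bigcup_{|\alpha'-\alpha|\le r}Q_{\alpha'}\qquad(\alpha\in\Z^d,\ r\in\N),
\]
and write $u_\alpha:=\|u\|_{L^2(Q_\alpha)}$. There is an integer $C_0$ such that the Dirichlet restriction of $H[t]$ to $B(\alpha,r)$ has at most $C_0L^d(2r+1)^d$ eigenvalues not exceeding $R+1$. On the lattice take $C_0=1$. Let $S(\alpha,r)$ be the list of the lowest $C_0L^d(2r+1)^d$ eigenvalues of this restriction. For $E\le R$ and $\psi\in H^2$ supported inside $B(\alpha,r)$,
\begin{equation}\label{quasimode}
  \min\{1,\dist(E,S(\alpha,r))\}\,\|\psi\|\le\|(H[t]-E)\psi\| .
\end{equation}

Introduce the scales
\[
  \ell_0:=4,\qquad\ell_n:=L^{2^{n-1}}\ \ (n\ge1),\qquad\eta_n:=\ell_{n+1}^{-30}\ \ (n\ge0).
\]
Put $\Sigma_0(\alpha):=S(\alpha,4)$. For $n\ge1$, let $\Sigma_n(\alpha)$ be the union of the lists $S(\alpha',3\ell_{n-1})$ over all $\alpha'$ with $B(\alpha',3\ell_{n-1})\subset B(\alpha,\ell_n)$. The list $\Sigma_n(\alpha)$ has at most $C\ell_{n+1}^4$ entries. It depends only on the $t_{\alpha'}$ with $|\alpha'-\alpha|\le\ell_n+1$.

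\subsubsection*{Step 1: successive detuning}
We find $t$ such that, for all $n\ge0$,
\begin{equation}\label{sep}
  \dist\big(\Sigma_n(\alpha),\Sigma_n(\alpha')\big)\ge2\eta_n
  \qquad\text{whenever}\quad2\ell_n+2<|\alpha-\alpha'|\le20\ell_{n+1}.
\end{equation}
Choose increasing integers $P_n\ge50\ell_{n+1}$ with $P_nL\in\cP$. We take $t=\sum_{n\ge0}t^{(n)}$, where $t^{(n)}$ is $P_n\Z^d$-periodic with values in $[0,b_n]$ and $b_n:=\frac12\ell_{n+1}^{-15}$. Then
\[
  \sum_{n\ge0}b_n\le\beta,\qquad\sum_{j>n}b_j\le\eta_n ,
\]
and the potential of $H[t]$ belongs to $\LP(\X)$. The terms after the $n$th move each eigenvalue by at most $\eta_n$. It is therefore enough to choose $t^{(n)}$, given the preceding terms, so that the partial sum satisfies the $n$th condition \eqref{sep} with $4\eta_n$ in place of $2\eta_n$.

Let the values of $t^{(n)}$ on $(\Z/P_n\Z)^d$ be independent and uniformly distributed in $[0,b_n]$. For $\alpha,\alpha'$ as in \eqref{sep}, the two lists depend on disjoint sets of $\nu=(2\ell_n+3)^d\le C\ell_{n+1}$ variables each.

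An entry $\lambda$ of $\Sigma_n(\alpha)$ increases by $s$ when all its $\nu$ variables increase by $s$. The cube $[0,b_n]^\nu$ is covered by the segments parallel to $(1,\dots,1)$ which start on its $\nu$ faces through the origin. Integration along these segments shows that $\lambda$ lies in a given interval $I$ with probability at most $\nu|I|/b_n$.

Let $\mathcal B_\alpha$ be the event that the required inequality fails for $\alpha$ and some $\alpha'$. There are at most $C\ell_{n+1}^2$ choices of $\alpha'$ and $C\ell_{n+1}^8$ pairs of entries. So the probability of $\mathcal B_\alpha$ is at most
\[
  C\ell_{n+1}^{11}\,\eta_n/b_n\le C\ell_{n+1}^{-4}.
\]
The event depends only on the class of $\alpha$ modulo $P_n$, and only on the variables within distance $21\ell_{n+1}$ of $\alpha$. Hence Proposition~\ref{prop:LLL} applies with $D=C\ell_{n+1}^2$ and provides $t^{(n)}$.

Every element of the hull is a translate of the potential of some $H[t']$, where $t'$ is a pointwise limit of shifts of $t$. Condition \eqref{sep} passes to such limits. It remains to show that \eqref{sep} implies uniform localisation below $R$, with constants depending only on $L$.

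\subsubsection*{Step 2: induction over the scales}
Fix $E\in[-R,R]$ and a solution $u$ of $H[t]u=Eu$. Call $\alpha$ \emph{$n$-resonant} if $\dist(E,\Sigma_n(\alpha))<\eta_n$, and \emph{$n$-regular} otherwise. Set
\[
  m_0:=20\log L,\qquad m_{n+1}:=m_n(1-19\ell_n/\ell_{n+1}),
\]
so that $m_n\ge1$ for all $n$. We claim that
\begin{equation}\label{decay}
  u_\alpha\le\tfrac12e^{-m_n\ell_n}\max_{|\alpha'-\alpha|\le\ell_n}u_{\alpha'}\qquad\text{for every $n$-regular $\alpha$.}
\end{equation}

For $n=0$, translate $\alpha$ to the origin and insert the function from Proposition~\ref{prop:rooms}, with $M=111$, into \eqref{quasimode}. This gives $u_\alpha\le CL^{-81}\max_{|\alpha'-\alpha|\le4}u_{\alpha'}$, whereas $e^{-m_0\ell_0}=L^{-80}$.

Assume \eqref{decay} for $n$, and consider an $(n+1)$-regular point, which we take to be $0$. Let $\mathcal R$ be the set of $n$-resonant $\alpha$ with $|\alpha|\le\ell_{n+1}$. By \eqref{sep}, its diameter is at most $2\ell_n+2<3\ell_n$.

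Let $\alpha\in\mathcal R$ with $|\alpha|\le\ell_{n+1}-4\ell_n$. Take a cut-off $\chi$ which equals $1$ on $B(\alpha,3\ell_n-1)$, vanishes outside $B(\alpha,3\ell_n)$, and varies only at distance at least $2$ from the boundaries of both cubes. Its first two derivatives can be bounded independently of $L$ and $n$. Apply \eqref{quasimode} to $\chi u$, using the interior gradient estimate in the continuum. Since $S(\alpha,3\ell_n)\subset\Sigma_{n+1}(0)$, we get
\[
  \eta_{n+1}u_\alpha\le C\ell_n\max_{|\alpha'-\alpha|=3\ell_n}u_{\alpha'} .
\]
All these $\alpha'$ are $n$-regular. Moreover, $C\ell_n\eta_{n+1}^{-1}e^{-m_n\ell_n}\le1$, because this quantity is $O(L^{-20})$ for $n=0$ and $O(\ell_n^{121}e^{-\ell_n})$ for $n\ge1$. Hence \eqref{decay} gives
\begin{equation}\label{resonant}
  u_\alpha\le\tfrac12\max_{|\alpha'-\alpha|\le4\ell_n}u_{\alpha'} .
\end{equation}

Let $r_*$ be the norm of some element of $\mathcal R$, or $0$ if $\mathcal R$ is empty. Let $f$ be the continuous function on $[0,\infty)$ which vanishes on $[\ell_{n+1}-4\ell_n,\infty)$, is constant within distance $7\ell_n$ of $r_*$, and has slope $-1$ elsewhere. Then $f(0)\ge\ell_{n+1}-18\ell_n$. Put
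\[
  F_\alpha:=e^{m_nf(|\alpha|)}u_\alpha\qquad\text{for }|\alpha|\le\ell_{n+1}.
\]
If $|\alpha|\le\ell_{n+1}-4\ell_n$, then $F_\alpha\le\frac12\max F$. For $\alpha\notin\mathcal R$ this follows from \eqref{decay}, as $f$ is $1$-Lipschitz. For $\alpha\in\mathcal R$ it follows from \eqref{resonant}, as the weight is constant on the points involved. So the maximum of $F$ is attained where $f=0$, and
\[
  u_0\le e^{-m_n(\ell_{n+1}-18\ell_n)}\max_{|\alpha|\le\ell_{n+1}}u_\alpha
  \le\tfrac12e^{-m_{n+1}\ell_{n+1}}\max_{|\alpha|\le\ell_{n+1}}u_\alpha .
\]
This proves \eqref{decay}.

\subsubsection*{Step 3: the eigenfunctions}
Let $u$ be a non-trivial polynomially bounded solution, and let $u_{\alpha_0}\ne0$. By \eqref{decay}, the point $\alpha_0$ is $n$-resonant for all $n$ from some $n_0$ on. Let $n\ge n_0$ and $r:=|\alpha-\alpha_0|\in[10\ell_n,10\ell_{n+1}]$. By \eqref{sep}, all points within $r/2$ of $\alpha$ are $n$-regular. We can thus iterate \eqref{decay} $\lfloor r/(2\ell_n)\rfloor\ge r/(3\ell_n)$ times, and obtain
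\begin{equation}\label{final}
  u_\alpha\le e^{-r/3}\max_{|\alpha'-\alpha|\le r/2}u_{\alpha'}\qquad\text{whenever }r=|\alpha-\alpha_0|\ge10\ell_{n_0}.
\end{equation}
Hence $u\in L^2(\X)$ and $E$ is an eigenvalue. There are only countably many eigenvalues, so by Proposition~\ref{prop:shnol} the spectrum in $(-\infty,R]$ is pure point.

Finally, let $u$ be a normalised eigenfunction with $E\le R$, and let $\alpha_0$ maximise $u_\alpha$. Then \eqref{decay} shows that $\alpha_0$ is $n$-resonant for every $n\ge0$. So \eqref{final} holds with $n_0=0$, and $u_\alpha\le e^{-|\alpha-\alpha_0|/3}$ for $|\alpha-\alpha_0|\ge40$. This is \eqref{ULE} with $\gamma=1/(3L)$ and an absolute constant $C$. On the lattice $[-R,R]$ contains the whole spectrum. Part~(i) is proved. \qed

\begin{rem}
On the lattice we also obtain dynamical localisation, uniformly over the hull (compare \cite{dRJLS}). By \eqref{ULE}, half of the mass of $\psi_n$ lies within a fixed distance of $x_n$. Bessel's inequality then bounds the number of eigenfunctions with a given centre. Summing the eigenfunction expansion gives
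\[
  \sup_{s\in\R}\big|\langle\delta_x,e^{-isH_U}\delta_y\rangle\big|\le C'e^{-\gamma|x-y|/2}.
\]
\end{rem}

\begin{rem}
Property \eqref{ULE} is inherited by tensor products. So in every dimension there are limit-periodic potentials on $\Z^d$ of arbitrarily small norm whose entire hull is uniformly localised.
\end{rem}

\section{Pure point spectrum at all energies}\label{sec:proof2}

We now prove Theorem~\ref{thm:main}\,(ii), so $\X=\R^d$. We work with potentials $P+K$, where $P$ is periodic and $K$ is real, continuous and compactly supported. Then $\sigma_{\rm ess}(H_{P+K})=\sigma(H_P)$. A \emph{discrete projection} of an operator is its spectral projection onto finitely many isolated eigenvalues of finite multiplicity. The inductive step is the following.

\begin{lem}\label{lem:step}
Let $P+K$ be as above, and let $\delta\in(0,1)$ and $\phi_1,\dots,\phi_m\in C_0^\infty(\R^d)$. Suppose that finitely many discrete projections of $H_{P+K}$ are given. Then there is $P'+K'$ of the same kind, with $\|P'-P\|_\infty\le\|K\|_\infty+\delta$ and $\|K'\|_\infty\le\delta$, such that
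\begin{enumerate}
\item[(a)] each given projection is within $\delta$, in norm, of a discrete projection of $H_{P'+K'}$;
\item[(b)] some discrete projection $\Pi$ of $H_{P'+K'}$ satisfies $\|(1-\Pi)\phi_j\|\le\delta$ for $j\le m$.
\end{enumerate}
\end{lem}

\subsubsection*{Step 1: adding detuned copies}
Let $\mathcal E$ be the finite set of eigenvalues belonging to the given projections. For $\lambda\in\mathcal E$ the operator $K(H_P-\lambda)^{-1}$ is compact, so $\lambda\in\sigma(H_{P+cK})$ only for a discrete set of $c$. Choose $s\in(0,1)$ such that $s\|K\|_\infty\le\delta/2$ and $\mathcal E$ does not meet $\sigma(H_{P+(1-s)K})$. Around each $\lambda\in\mathcal E$ take a closed disc which meets this spectrum nowhere and meets $\sigma(H_{P+K})$ only in $\lambda$. We make the discs disjoint.

For large $q\in\cP$ put
\[
  P_q:=P+(1-s)\sum_{y\in q\Z^d}K(\cdot-y).
\]
The potential $P_q+sK$ has the original defect $K$ at the origin and detuned copies elsewhere. Take $0\le\chi\in C_0^\infty((-1,1)^d)$ with $\sum_{n\in\Z^d}\chi(\cdot-n)^2=1$, and put $\chi_y(x):=\chi((x-y)/q)$. Let $G_0(z)$ be the resolvent of $H_{P+K}$, and let $G_y(z)$ be that of $H_{P+(1-s)K(\cdot-y)}$ for $y\ne0$.

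The supports of the $\chi_y$ have bounded overlap, and each meets only its own defect. Therefore, uniformly for $z$ on the boundaries of the discs,
\[
  (H_{P_q+sK}-z)\sum_y\chi_yG_y(z)\chi_y=1-\sum_y[\Delta,\chi_y]G_y(z)\chi_y=1+O(1/q).
\]
So these circles lie in the resolvent set of $H_{P_q+sK}$, and its resolvent there is $\sum_y\chi_yG_y\chi_y+O(1/q)$. The terms with $y\ne0$ are holomorphic in the discs. Hence the Riesz projection for the disc around $\lambda$ is $\chi_0\Pi_\lambda\chi_0+O(1/q)$, where $\Pi_\lambda$ is the eigenprojection of $H_{P+K}$. It converges to $\Pi_\lambda$ in norm, because $\Pi_\lambda$ has finite rank.

Fix $q$ so that (a) holds for $P_q+sK$ with $\delta/2$ in place of $\delta$. Then fix $\delta'\in(0,\delta/2)$ so that (a) holds after every further perturbation of norm at most $2\delta'$.

\subsubsection*{Step 2: creating new eigenvalues}
Choose $R$ so large that $\|1_{(R,\infty)}(H_U)\phi_j\|\le\delta/3$ for $j\le m$, whenever $\|U-P_q-sK\|_\infty\le1$. This is possible because the norms $\|H_U\phi_j\|$ are bounded.

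Apply Section~\ref{sec:rooms} with $V_0=P_q$, $\eps=\delta'/4$ and $t=0$, increasing $R$ if necessary. Let $P'$ be the potential of $H[0]$. It is $L\Z^d$-periodic and within $\delta'$ of $P_q$. Each $E$ in
\[
  B:=\sigma(H_{P'})\cap(-\infty,R]
\]
admits a solution with $L\Z^d$-periodic modulus. Proposition~\ref{prop:rooms} with $M=3$ and \eqref{quasimode} then give $\dist(E,S(0,4))\le CL^{-3}$. As $S(0,4)$ has at most $CL^2$ entries, $|B|\le C/L$.

Take a continuous compactly supported $\zeta$, with $0\le\zeta\le1$, which equals $1$ on the supports of the $\phi_j$. By Proposition~\ref{prop:average}, for $L$ large enough there is $\tau\in[0,\delta']$ such that $K':=sK+\tau\zeta^2$ satisfies
\[
  \|1_B(H_{P'+K'})\phi_j\|\le\delta/3\qquad\text{for }j\le m .
\]
The spectrum of $H_{P'+K'}$ in $(-\infty,R]\setminus B$ consists of discrete eigenvalues. Taking sufficiently many of them gives (b). Property (a) and the bounds on $P'$ and $K'$ hold by construction. This proves Lemma~\ref{lem:step}.

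\subsubsection*{Step 3: the limit}
Let $P^{(0)}$ be periodic, $K^{(0)}=0$, $\eps\in(0,1)$ and $\delta_n:=2^{-n}\eps$. Let $\phi_1,\phi_2,\dots\in C_0^\infty(\R^d)$ be unit vectors with dense span. At the $n$th step apply Lemma~\ref{lem:step} to $P^{(n-1)}+K^{(n-1)}$, with $\delta=\delta_n$, the vectors $\phi_1,\dots,\phi_n$ and the projections from the previous step. We obtain potentials $V_n=P^{(n)}+K^{(n)}$ and discrete projections $\Pi_n^1,\dots,\Pi_n^n$ of $H_{V_n}$ with
\[
  \|\Pi_n^m-\Pi_{n-1}^m\|\le\delta_n\quad(m<n),\qquad\|(1-\Pi_n^n)\phi_j\|\le\delta_n\quad(j\le n).
\]
The sequences $P^{(n)}$ and $V_n$ converge uniformly to the same $V_\infty\in\LP(\R^d)$, and $\|V_\infty-P^{(0)}\|_\infty\le2\eps$.

For fixed $m$, the projections $\Pi_n^m$ form a Cauchy sequence in norm. Their limit $\Pi^m$ has finite rank. It commutes with the resolvent of $H_{V_\infty}$, because $H_{V_n}\to H_{V_\infty}$ in the norm-resolvent sense. So its range is spanned by eigenfunctions of $H_{V_\infty}$. Since $\|(1-\Pi^m)\phi_j\|\le2\delta_m$ for $j\le m$, the eigenfunctions are complete. Part~(ii) is proved. \qed

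\section{Discussion}\label{sec:discussion}

We do not know whether Theorem~\ref{thm:main} holds for $d\ge3$. The present proof does not extend, because in three dimensions bands can touch at Weyl points which survive all small perturbations of the same period; see, for example, \cite{LW}.

In the continuum, part~(i) controls the whole hull but only bounded energies, while part~(ii) controls all energies but only one potential. We do not know whether a dense set of potentials in $\LP(\R^2)$ has pure point spectrum at all energies on the entire hull. To combine the two constructions we would need a quantitative lower bound for the separation of the bands in Proposition~\ref{prop:simple}.

\begin{thebibliography}{99}

\bibitem{AlonSpencer} N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{Avila} A.~Avila, \emph{On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{288} (2009), 907--918.

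\bibitem{AD} A.~Avila and D.~Damanik, \emph{Pure point spectrum is generic}, arXiv:2606.12121.

\bibitem{AS} J.~Avron and B.~Simon, \emph{Almost periodic Schr\"odinger operators. I. Limit periodic potentials}, Comm. Math. Phys. \textbf{82} (1981), 101--120.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Chulaevsky} V.~Chulaevsky, \emph{Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials}, J. Funct. Anal. \textbf{267} (2014).

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Sur les singularit\'es de van Hove g\'en\'eriques}, M\'em. Soc. Math. France \textbf{46} (1991), 99--110.

\bibitem{CH} J.-M. Combes and P.~D. Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. \textbf{124} (1994), 149--180.

\bibitem{DF} D.~Damanik and J.~Fillman, \emph{Spectral properties of limit-periodic operators}, arXiv:1802.05794.

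\bibitem{DFG} D.~Damanik, J.~Fillman, and A.~Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e \textbf{20} (2019), 1393--1402.

\bibitem{DG0} D.~Damanik and Z.~Gan, \emph{Spectral properties of limit-periodic Schr\"odinger operators}, Commun. Pure Appl. Anal. \textbf{10} (2011), 859--871.

\bibitem{DG1} D.~Damanik and Z.~Gan, \emph{Limit-periodic Schr\"odinger operators with uniformly localized eigenfunctions}, J. Anal. Math. \textbf{115} (2011), 33--49.

\bibitem{DG2} D.~Damanik and Z.~Gan, \emph{Limit-periodic Schr\"odinger operators on $\Z^d$: uniform localization}, J. Funct. Anal. \textbf{265} (2013), 435--448.

\bibitem{DGor} D.~Damanik and A.~Gorodetski, \emph{An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators}, Adv. Math. \textbf{297} (2016), 149--173.

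\bibitem{dRJLS} R.~del Rio, S.~Jitomirskaya, Y.~Last, and B.~Simon, \emph{Operators with singular continuous spectrum. IV}, J. Anal. Math. \textbf{69} (1996), 153--200.

\bibitem{vDK} H.~von Dreifus and A.~Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989), 285--299.

\bibitem{Gan} Z.~Gan, \emph{Spectral properties of limit-periodic Schr\"odinger operators}, Ph.D. thesis, arXiv:1205.6686.

\bibitem{GKK} M.~Gl\"uck, A.~R. Kolovsky, and H.~J. Korsch, \emph{Wannier--Stark resonances in optical and semiconductor superlattices}, Phys. Rep. \textbf{366} (2002), 103--182.

\bibitem{KL} Yu.~Karpeshina and Y.-R. Lee, \emph{Spectral properties of a limit-periodic Schr\"odinger operator in dimension two}, J. Anal. Math. \textbf{120} (2013), 1--84.

\bibitem{Kirsch} W.~Kirsch, \emph{An invitation to random Schr\"odinger operators}, Panor. Synth\`eses \textbf{25}, Soc. Math. France, 2008, 1--119.

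\bibitem{KrLo} D.~Krej\v{c}i\v{r}\'ik and V.~Lotoreichik, \emph{Quasi-conical domains with embedded eigenvalues}, arXiv:2205.08172.

\bibitem{LW} C.~Lyman and M.~I. Weinstein, \emph{Existence and stability of Weyl points}, arXiv:2610.40963.

\bibitem{MC} S.~A. Molchanov and V.~A. Chulaevskii, \emph{The structure of a spectrum of the lacunary-limit-periodic Schr\"odinger operator}, Funct. Anal. Appl. \textbf{18} (1984), 343--344.

\bibitem{Nenciu} G.~Nenciu, \emph{Dynamics of band electrons in electric and magnetic fields: rigorous justification of the effective Hamiltonians}, Rev. Modern Phys. \textbf{63} (1991), 91--127.

\bibitem{OAI} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Panati} G.~Panati, \emph{Triviality of Bloch and Bloch--Dirac bundles}, Ann. Henri Poincar\'e \textbf{8} (2007), 995--1011.

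\bibitem{PST} G.~Panati, H.~Spohn, and S.~Teufel, \emph{Effective dynamics for Bloch electrons: Peierls substitution and beyond}, Comm. Math. Phys. \textbf{242} (2003), 547--578.

\bibitem{Simon} B.~Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. \textbf{7} (1982), 447--526.

\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

\end{thebibliography}

\end{document}
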